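\documentclass[11pt]{article}
\usepackage[a4paper,width=150mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,parskip}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dev}{dev}

\title{Quotients of hyperbolic space with prescribed\\ Pontryagin numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
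Hyperbolic manifolds have zero rational Pontryagin classes. We show that this restriction disappears for manifolds of the form $\HH^n/\Gamma$, where the cocompact lattice $\Gamma$ may have torsion. In each dimension $4k$, such manifolds realize every signature, and they realize the Pontryagin numbers of any closed oriented smooth manifold up to a fixed odd factor. More generally, every closed connected oriented smooth $n$-manifold, $n\ge3$, is the target of a map from such a quotient that preserves all higher Pontryagin numbers up to its degree, which is positive and depends only on $n$.
\end{abstract}

\section{Introduction}\label{sec:intro}
Let $\Gamma$ be a cocompact lattice of orientation-preserving isometries of $\HH^n$. The orbit space $\HH^n/\Gamma$ is a PL manifold exactly when all point stabilizers are generated by rotations about subspaces of codimension~$2$~\cite{lange}. In this case we call it a \emph{hyperbolic quotient}. Gromov asked what restrictions there are on the manifolds that arise in this way; see~\cite[Question~36]{fine-panov} and~\cite[Question~2.1]{panov-petrunin}.

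For torsion-free $\Gamma$, characteristic classes have lately received much attention. Martelli, Riolo and Slavich~\cite{non-spin} constructed closed orientable hyperbolic manifolds with $w_2\ne0$. Chen obtained $w_{4k-1}\ne 0$, and hence examples with no $\mathrm{spin}^c$ structure~\cite{chen}, as well as closed hyperbolic manifolds that do not bound~\cite{noncobordant}. Bustamante, Reyes and Riolo~\cite{brr} then found nonzero integral Pontryagin classes. All these classes have finite order, and they must: a hyperbolic manifold is conformally flat, so its rational Pontryagin classes are zero.

We prove that the situation is entirely different in the presence of torsion.

\begin{thm}\label{thm:main}
For every $k\ge1$ there is an odd integer $d$ such that, for each closed oriented smooth $4k$-manifold $N$, some hyperbolic quotient has the Pontryagin numbers of $N$ multiplied by $d$. We can take $d=1$ if $k\le3$, or if $N$ is a disjoint union of products of complex projective spaces, with any orientations.
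\end{thm}

In particular, every integer is the signature of a manifold $\HH^{4k}/\Gamma$. We are not aware of earlier hyperbolic quotients of dimension $\ge8$ with a nonzero Pontryagin number.

The theorem has a version that involves all of rational cohomology. If $g\colon Q\to X$ is a map from a closed oriented manifold, its \emph{Pontryagin numbers} are the classes
\begin{equation}
g_*(p_I(Q)\cap[Q])\in H_*(X;\QQ),
\end{equation}
where $p_I$ runs over the monomials in the rational Pontryagin classes, including $1$. They determine the rational bordism class of $g$, and thus the higher signatures.

\begin{thm}\label{thm:higher}
For every $n\ge3$ there is an integer $d>0$ such that each closed connected oriented smooth $n$-manifold $N$ admits a map $g\colon Q\to N$ of degree $d$ from a hyperbolic quotient, with
\begin{equation}
g_*(p_I(Q)\cap[Q])=d\cdot p_I(N)\cap[N]\qquad\text{for all $I$.}
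\end{equation}
\end{thm}

So rational bordism gives no restriction in Gromov's question. Both theorems are deduced from an exact statement.

\begin{thm}\label{thm:exact}
Let $X$ be a path-connected space and $n\ge3$. Let $x\in\Omega_n^{SO}(X)$ be a sum of classes of the form
\begin{equation}\label{eq:generators}
\pm\,[A\times\CP^{k_1}\times\dots\times\CP^{k_s}\longrightarrow A\longrightarrow X],
\end{equation}
with $A$ closed, connected and stably parallelizable. Then some map from a hyperbolic quotient to $X$ has the same Pontryagin numbers as $x$.
\end{thm}

The starting point is the classical description of $\CP^k$ as a torus modulo a subgroup of a reflection group (see~\cite{looijenga}). We would like to make this torus hyperbolic while keeping its stabilizers. Charney and Davis~\cite{charney-davis} constructed a hyperbolic substitute for the cube, and it was observed in~\cite{brr} that it turns flat cubical manifolds into hyperbolic ones. However, symmetries of this cube may have unwanted fixed points, where the quotient is not a manifold.

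We use instead a substitute for an oblique parallelepiped, with no symmetry, whose copies tile a Weyl chamber. They do not tile the torus, so we first map the torus to Euclidean space with folds, by a theorem of Eliashberg~\cite{eliashberg}. Its positive and negative parts become two hyperbolic manifolds with the same ends. The main step is to embed the negative part in a closed hyperbolic manifold, where it can be exchanged for the positive part. As in the embedding theorems of~\cite{embedding,chen}, this rests on subgroup separability. The use of an immersion to pull back a geometric structure is borrowed from the torus trick of Kirby and its hyperbolic version~\cite{sullivan}.

Our method falls short of a complete answer in two respects. First, we cannot remove the odd factor from Theorem~\ref{thm:main} when $k\ge4$.

\begin{question}
Is every closed oriented smooth manifold of dimension $\ge2$ PL cobordant to a hyperbolic quotient?
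\end{question}

Second, we control numbers rather than classes.

\begin{question}
Can the map of Theorem~\ref{thm:higher} be chosen so that $g^*p_i(N)=p_i(Q)$ rationally?
\end{question}

\subsection*{Structure of the paper}
Section~\ref{sec:pontryagin} expresses the Pontryagin classes of certain orbit spaces in terms of the mirrors of a reflection group. The folding map is built in Section~\ref{sec:folds}, and the hyperbolic tiles in Section~\ref{sec:tiles}. In Section~\ref{sec:main} we combine them and prove the three theorems.

\section{Pontryagin classes}\label{sec:pontryagin}
Here we reduce the computation of Pontryagin numbers to that of some fixed point sets.

Fix a decomposition $n=a+2(k_1+\dots+k_s)$, with $n\ge 3$, $a,s\ge0$ and $k_i\ge1$, and put
\begin{equation}
V\coloneqq\RR^a\oplus V_0,\qquad V_0\coloneqq\bigoplus_{i=1}^s\{z\in\CC^{k_i+1}\mid z_0+\dots+z_{k_i}=0\}.
\end{equation}
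Let $W\coloneqq\prod_i(S_{k_i+1}\times S_{k_i+1})$ act by permuting the real parts and, independently, the imaginary parts of the coordinates. It is the Weyl group of a root system $\Phi\subset V_0$, with roots of squared length $2$ and reflections $s_\alpha$. The diagonal subgroup $K\coloneqq\prod_iS_{k_i+1}$ permutes the complex coordinates.

A subgroup of $W$ generated by reflections is a \emph{Young subgroup}, that is, the product of the symmetric groups on the blocks of a partition. It therefore contains every element of $W$ that is the identity on its fixed subspace.

\begin{defin}
A \emph{$\Phi$-manifold} is a closed oriented Riemannian $n$-manifold $M$, possibly disconnected, with zero rational Pontryagin classes, together with an isometric $W$-action and a continuous normal vector field $\nu_\alpha$ along each fixed set $M^\alpha\coloneqq\operatorname{Fix}(s_\alpha)$, such that:
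\begin{itemize}
\item every $s_\alpha$ reverses the orientation;
\item every stabilizer $W_x$ is generated by reflections;
\item for every $x$, some $W_x$-equivariant isometry $V\to T_xM$ sends $\alpha$ to $\nu_\alpha(x)$ whenever $s_\alpha\in W_x$.
\end{itemize}
\end{defin}

The $M^\alpha$ are then cooriented hypersurfaces. If $J$ is an ordered set of linearly independent roots, the intersection $M^J\coloneqq\bigcap_{\alpha\in J}M^\alpha$ is transverse, and hence oriented. We set $M^\varnothing\coloneqq M$.

An intersection of Young subgroups of $S_{k_i+1}$ is a Young subgroup. So $K\cap W_x$ is generated by transpositions of complex coordinates, which are rotations. Thus $M/K$ is a closed oriented PL manifold~\cite{lange}.

\begin{example}\label{ex:torus}
Let $A$ be a closed connected oriented stably parallelizable $a$-manifold, let $\Lambda\subset V_0$ be the root lattice, and put
\begin{equation}
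T\coloneqq A\times V_0/\Lambda.
\end{equation}
Since $\Lambda\rtimes W$ is an affine reflection group, $T$ is a $\Phi$-manifold with $\nu_\alpha=\alpha$. The $i$-th factor of $V_0/\Lambda$ consists of the $(k_i+1)$-tuples with sum zero on the elliptic curve $\CC/\ZZ[\sqrt{-1}]$. By Abel's theorem, the unordered tuples form a complete linear system of dimension $k_i$. Hence
\begin{equation}
T/K\cong A\times\CP^{k_1}\times\dots\times\CP^{k_s}.
\end{equation}
By Novikov's theorem, this homeomorphism preserves rational Pontryagin classes.
\end{example}

\begin{prop}\label{prop:mirrors}
There are constants $c_{I,J}\in\CC$ such that every $\Phi$-manifold $M$, with orbit map $\pi\colon M\to M/K$, satisfies
\begin{equation}
p_I(M/K)\cap[M/K]=\sum_Jc_{I,J}\,\pi_*[M^J].
\end{equation}
\end{prop}
\begin{proof}
Zagier's formula~\cite{zagier} for the Hirzebruch class of an orbit space states that $\pi^*L(M/K)=\sum_{g\in K}L(g,M)$. Here $L(g,M)$ is the Gysin image of the class on the fixed set $M^g$ that appears in the $G$-signature theorem. That class is a universal expression in the rational characteristic classes of $TM^g$ and of the eigenbundles of $g$ in the normal bundle.

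Choose a basis $J(g)\subset\Phi$ of $(V^g)^\perp$. Stabilizers are Young subgroups, so $M^g=M^{J(g)}$. The fields $\nu_\alpha$, $\alpha\in J(g)$, trivialize the normal bundle, and $g$ acts in this frame by the same matrix as on $(V^g)^\perp$. The eigenbundles are thus trivial, and $TM^g$ has zero rational Pontryagin classes. Writing $h_\alpha\in H^1(M)$ for the dual of $M^\alpha$, we get
\begin{equation}
L(g,M)=c(g)\prod_{\alpha\in J(g)}h_\alpha,
\end{equation}
with $c(g)$ independent of $M$. It follows that $\pi^*p_I(M/K)$ is a universal polynomial in the $h_\alpha$.

A product of classes $h_\alpha$ over an independent set $J$ is dual to $M^J$. If a root $\beta$ lies in the span of $J$, then $M^J\subset M^\beta$, and $h_\beta$ vanishes on $M^J$ because $M^\beta$ is two-sided. So all other products are zero. Cap with $[M]$, apply $\pi_*$ and divide by $|K|$.
\end{proof}

\section{Folding maps}\label{sec:folds}
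The goal of this section is an equivariant map $T\to V$ that is a local homeomorphism away from a hypersurface, along which it folds.

Let $F$ be an oriented $d$-manifold. A smooth map $f\colon F\to\RR^d$ is a \emph{fold map} if near each point it is a diffeomorphism or is equivalent to $(x_1,\dots,x_{d-1},x_d^2)$. Its critical set $\Sigma$ bounds the closed region $F_-$ where the Jacobian is $\le0$.

Given any region $F_-$ bounded by a hypersurface $\Sigma$, choose a function $\sigma$ with regular zero set $\Sigma$ and $F_-=\{\sigma\le0\}$, and a vector field $\eta$ with $d\sigma(\eta)>0$ along $\Sigma$. Then $\xi\coloneqq(\eta,\sigma)$ is a nowhere zero section of $TF\oplus\RR$. A \emph{formal fold map} along $\Sigma$ is an orientation-preserving trivialization
\begin{equation}
\Theta\colon TF\oplus\RR\to\RR^d\oplus\RR\qquad\text{with}\quad\Theta(\xi)=(0,1).
\end{equation}
A fold map $f$ induces one: take $\eta\in\ker df$ along $\Sigma$ and a linear form $\lambda$ with $\lambda(\xi)=1$, and set
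\begin{equation}
\Theta_f(v,t)\coloneqq\big(df(v)-t\,df(\eta)/\sigma,\ \lambda(v,t)\big).
\end{equation}
All the choices involved form contractible spaces. We use the following form of the folding theorem; the quotient $(TF\oplus\RR)/\RR\xi$ is the folded tangent bundle of~\cite{gromov,cannas}.

\begin{thm}[Eliashberg {\cite{eliashberg}}; see also {\cite[Section~2.1.3]{gromov}}]\label{thm:eliashberg}
Let $d\ge2$. Let $\Theta$ be a formal fold map along $\Sigma$ which is induced by a fold map near a closed set $F_0\subset F$. If $\Sigma$ meets every component of $F\setminus F_0$, then $\Theta$ is homotopic, relative to a neighborhood of $F_0$, to one induced by a fold map with critical set $\Sigma$ that agrees with the given map near $F_0$.
\end{thm}

Let $\Delta\subset V_0$ be an alcove of $\Lambda\rtimes W$; it is a product of simplices. Then $P\coloneqq A\times\Delta$ meets each $W$-orbit of $T$ exactly once. Each facet $F_j$ of $P$ is cut out by an affine function $\rho_j\ge0$ whose gradient is a root $\alpha_j$. Fix a closed ball $B\subset A$, with $B=A$ if $A$ is a point.

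\begin{prop}\label{prop:fold}
There is a fold map $f\colon P\to V$, with critical set transverse to all faces, such that:
\begin{enumerate}
\item $\ip f{\alpha_j}=\rho_j$ near $F_j$, for every $j$;
\item $P_-$ is nonempty, lies in $\operatorname{int}B\times\Delta$ and contains no $0$-dimensional face;
\item $P\setminus P_-$ is connected.
\end{enumerate}
\end{prop}
\begin{proof}
For large $l$, call a trivialization $\Theta\colon TP\oplus\RR^l\to V\oplus\RR^l$ \emph{adapted} if $\ip{\Theta(\cdot)}{\alpha_j}=d\rho_j$ along each $F_j$. A stable framing of $A$ provides one, which we take orientation-preserving. Over a face $F$, it restricts to a trivialization $TF\oplus\RR^l\to V_F\oplus\RR^l$, where $V_F$ is the intersection of the $\alpha_j^\perp$ with $F\subset F_j$. We use it to match the orientations of $F$ and $V_F$. The adapted trivializations over $F$ with a given restriction form an affine space. A fold map satisfying (1) induces an adapted trivialization, if we choose $\eta$ with $d\rho_j(\eta)=0$ near $F_j$ and stabilize.

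We define $f$ near the faces in order of increasing dimension, and we homotope $\Theta$ through adapted trivializations so that it agrees with the stabilization of $\Theta_f$ near the faces already treated. Near a $0$-dimensional face $\{v\}$, put $f(x)=x-v$.

Let $F$ be a face of dimension $d\ge1$, with $f$ given near $\partial F$. The pair $(\mathrm{GL}_{d+l},\mathrm{GL}_{d+1})$ is $d$-connected. So, after a homotopy relative to a neighborhood of $\partial F$, the restriction of $\Theta$ is the stabilization of some $\Theta'\colon TF\oplus\RR\to V_F\oplus\RR$. The region $F_-$ is prescribed near $\partial F$, where it is a product in a suitable collar. Close it off inside a thin part of this collar.

Nowhere zero sections of $TF\oplus\RR$ with given boundary values are classified up to homotopy by an integer. Adding to $F_-$ a new component $\Omega$ in the interior changes the integer of $\xi$ by $\chi(\Omega)$, up to a fixed sign. This is the Poincar\'e--Hopf theorem, applied to the points where $\xi$ is a negative multiple of $(0,1)$. If $d\ge2$, we may use small balls, with $\chi=1$, and small standard handlebodies with two $1$-handles, with $\chi=-1$. Adding a nonempty collection of these, all in $\operatorname{int}B\times\Delta$, we make $\xi$ homotopic to $\Theta'^{-1}(0,1)$. Lifting the homotopy turns $\Theta'$ into a formal fold map, and Theorem~\ref{thm:eliashberg} extends $f$ to a fold map $F\to V_F$ in its class.

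If $d=1$, we can only add intervals. On the other hand, we can change $\Theta'$ by any even number of full turns without changing its stable class. So again we obtain a formal fold map, with at least one interval in $F_-$. There is a function with these intervals of decrease, nondegenerate critical points and the prescribed germs at $\partial F$. It lies in the right class, since formal fold maps along $\Sigma$ now form a contractible space.

Finally, extend $f$ smoothly to a neighborhood of $F$ in $P$, keeping it unchanged near $\partial F$ and respecting the affine conditions (1). Near $F$, the extension is a family of deformations of $f|_F$, parametrized by the $\rho_j$ with $F\subset F_j$. Folds are stable, so it is a fold map on a smaller neighborhood, with critical set transverse to $F$. Homotopy extension completes the inductive step. Property (2) holds by construction. At the last step we have $d=n\ge3$, so neither the collar region nor the added components disconnect $P$, which gives (3).
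\end{proof}

\begin{cor}\label{cor:fold}
There are a continuous equivariant map $f\colon T\to V$, a continuous invariant function $\sigma\colon T\to\RR$ and $\eps>0$ such that:
\begin{enumerate}
\item $f$ is a local homeomorphism on $\{\sigma\ne0\}$, orientation-preserving on $\{\sigma>0\}$;
\item $\{|\sigma|<3\eps\}$ has an equivariant involution $\iota$ with $f\iota=f$ and $\sigma\iota=-\sigma$;
\item $\{\sigma\le3\eps\}$ lies in $B\times V_0/\Lambda$ and misses every $T^J$ with $|J|=n$;
\item $\{\sigma\ge2\eps\}/W$ is connected, and $\{\sigma\le-2\eps\}$ is nonempty.
\end{enumerate}
\end{cor}
\begin{proof}
Near the critical set in $P$, let $\iota$ exchange the two sheets of the fold. It preserves the facets, by Proposition~\ref{prop:fold}(1), and we may choose $\sigma$ odd under $\iota$. Take $\eps$ small, and extend $f,\sigma,\iota$ to $T$ using the action. This is possible because the stabilizer of $x\in P$ is generated by the $s_{\alpha_j}$ with $x\in F_j$, which fix $f(x)$. If $\sigma(x)\ne0$, then $f$ maps a neighborhood of $x$ in $P$ homeomorphically onto a neighborhood of $f(x)$ in a closed Weyl chamber of $W_x$. This proves (1). The other properties follow from the proposition.
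\end{proof}

\section{Hyperbolic tiles}\label{sec:tiles}
We now replace $V$ with a hyperbolic manifold $\wh V$ on which $W$ acts with the same stabilizers. The construction is an oblique variant of the one in~\cite{charney-davis}.

\subsection{The flat tiling}
Let $\beta_1,\dots,\beta_a$ be an orthonormal basis of $\RR^a$, and let $\beta_{a+1},\dots,\beta_n$ be simple roots. The hyperplanes $\ip v{\beta_i}\in\ZZ$ cut the closed chamber
\begin{equation}
\mathcal C\coloneqq\{v\in V\mid\ip v{\beta_i}\ge0\text{ for }i>a\}
\end{equation}
into parallelepipeds. Their $W$-translates form a face-to-face tiling of $V$, and we call them \emph{flat tiles}.

Only finitely many pairs $(C,C')$ occur as the tangent cones of two flat tiles at a common point. Consider unit vectors $u\in C$ and $u'\in C'$ with
\begin{equation}\label{eq:variation}
\ip{u+u'}e\le0\qquad\text{for all }e\in C\cap C'.
\end{equation}
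They are distinct, as otherwise we could take $e=u$. By compactness, their angle is at least some constant $\theta>0$.

We fix $r>0$ so large that the following standard fact holds. Take a broken geodesic in $\HH^n$ with at least three segments and all angles $\ge\theta$, in which all segments but the first and the last have length $\ge r$; those two may be degenerate. Then its endpoints are distinct, and the geodesic joining them lies at uniformly bounded distance from it. Indeed, for large $r$, the perpendicular bisectors of the long segments bound nested half-spaces, and the path is a uniform quasi-geodesic.

\subsection{The lattice}
Let $\Bbbk\coloneqq\QQ(\sqrt2,\dots,\sqrt{n+1})$, and choose $\delta\in\Bbbk$ positive with all other conjugates negative. We realize $\HH^n$ using the form
\begin{equation}
q\coloneqq-\delta x_0^2+x_1^2+\dots+x_n^2,
\end{equation}
which depends only on $n$. By Gram--Schmidt, we can identify $V$ with $\{x_0=0\}$ so that the $\beta_i$ have coordinates in $\Bbbk$. Then $W<\mathrm O(q,\Bbbk)$ fixes the point $o\in\HH^n$ with $T_o\HH^n=V$, and we orient $\HH^n$ by $V$. For a spacelike vector $v$, let $H_v$ be the orthogonal hyperplane. For a set $J$ of vectors, put $H_J\coloneqq\bigcap_{v\in J}H_v$.

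Arithmetic subgroups of $\mathrm O^+(q,\Bbbk)$ are cocompact lattices. We need three results about them.
\begin{itemize}
\item They are cubulated, and their convex cocompact subgroups are separable~\cite{bhw}.
\item Products of two convex cocompact subgroups are separable~\cite{minasyan}.
\item Let a finite group act by automorphisms on a cubulated hyperbolic group, preserving a finite family $\mathcal Q$ of quasiconvex subgroups. Then each finite-index subgroup contains an invariant normal subgroup $\Gamma_0$ of finite index with
\begin{equation}\label{eq:brr}
\Gamma_0\cap QQ'\subset(\Gamma_0\cap Q)(\Gamma_0\cap Q')\qquad\text{for all }Q,Q'\in\mathcal Q;
\end{equation}
this is~\cite[Theorem~E]{brr}.
\end{itemize}

Choose $r=r_0<r_1<\dots<r_{n+1}$ so that, for each $J\subset\{\beta_1,\dots,\beta_n\}$, a point within distance $r_i$ of every $H_\beta$ with $\beta\in J$ is within $r_{i+1}$ of $H_J$. Put $\Psi\coloneqq\Phi\cup\{\beta_1,\dots,\beta_a\}$.

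\begin{lemma}\label{lemma:lattice}
There is a torsion-free arithmetic subgroup $\Gamma_0<\mathrm{SO}^+(q,\Bbbk)$, normalized by $W$, with the following properties.
\begin{enumerate}
\item Let $\alpha,\beta\in\Psi$ and $\gamma,\gamma'\in\Gamma_0$. If $H_{\gamma\alpha}$ and $H_{\gamma'\beta}$ are at distance $\le2r_{n+1}$, then $\ip{\gamma\alpha}{\gamma'\beta}=\ip\alpha\beta$. If moreover $\alpha=\beta$, then $\gamma\alpha=\gamma'\alpha$.
\item Let $Y_\alpha$ be the image of $H_\alpha$ in $M_0\coloneqq\HH^n/\Gamma_0$. For $J\subset\{\beta_1,\dots,\beta_n\}$, the intersection $\bigcap_{\beta\in J}Y_\beta$ is the image of $H_J$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a $W$-invariant $\mathcal O_\Bbbk$-lattice containing $\Psi$, and let $\Gamma(m)$ be its principal congruence subgroup of level $m\ge3$ in $\mathrm{SO}^+(q,\Bbbk)$. For $\gamma,\gamma'\in\Gamma(m)$, the number $t=\ip{\gamma\alpha}{\gamma'\beta}-\ip\alpha\beta$ belongs to $m$ times a fixed fractional ideal. Its nontrivial conjugates have absolute value $\le4$, since the conjugate forms are definite, and $|t|$ is bounded in terms of the distance. For large $m$, taking the norm gives $t=0$. The last claim in (1) is the equality case of the Cauchy--Schwarz inequality for a definite conjugate.

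For independent $J\subset\Psi$, let $Q_J<\Gamma(m)$ be the subgroup fixing each vector of $J$. It acts cocompactly on $H_J$. For $\beta\in\Psi$, the elements $\gamma$ with $H_\beta\cap\gamma H_J\ne\varnothing$ therefore form finitely many double cosets $Q_\beta\gamma Q_J$. By separability of $Q_\beta Q_J$, some normal subgroup of finite index misses all the nontrivial ones, for all $\beta$ and $J$. Choose a $W$-invariant $\Gamma_0$ inside it, satisfying~\eqref{eq:brr} for the family $\{Q_J\}$.

Now suppose that $\gamma\in\Gamma_0$ and $H_\beta\cap\gamma H_J\ne\varnothing$. Then $\gamma=\gamma_1\gamma_2$ with $\gamma_1\in\Gamma_0\cap Q_\beta$ and $\gamma_2\in Q_J$, so the intersection is $\gamma_1(H_\beta\cap H_J)$. Induction on $|J|$ gives (2).
\end{proof}

By (1), each $Y_\alpha$ is embedded and has a normal vector field induced by $\alpha$. The group $W$ acts on $M_0$, and for $\alpha\in\Phi$ the element $s_\alpha$ acts near $Y_\alpha$ as the reflection. It may well have other fixed points, which we must avoid.

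\begin{defin}
A $W$-manifold $M$ with an equivariant local isometry to $M_0$ is \emph{standard} if each stabilizer $W_x$ is generated by reflections $s_\alpha$ for which $x$ maps into $Y_\alpha$.
\end{defin}

\begin{lemma}\label{lemma:standard}
A closed standard manifold is a $\Phi$-manifold, with orientation and normal fields pulled back from $M_0$.
\end{lemma}
\begin{proof}
Let $\Phi_x$ be the set of roots $\alpha$ such that $x$ maps into $Y_\alpha$. It is invariant under its own reflections, because $wY_\alpha=Y_{w\alpha}$. So it contains every $\alpha$ with $s_\alpha\in W_x$. By Lemma~\ref{lemma:lattice}(1), sending $\alpha\in\Phi_x$ to the normal vector of $Y_\alpha$ preserves inner products. This assignment extends to an isometry $V\to T_xM$, which is $W_x$-equivariant. Finally, $M$ is hyperbolic, so its rational Pontryagin classes vanish.
\end{proof}

\subsection{The hyperbolic tiling}
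Write $Y_i\coloneqq Y_{\beta_i}$. Cutting $M_0$ along $Y_1,\dots,Y_n$ gives a compact manifold with corners $C_0$. All its faces are connected, and so is $C_0$ itself. To see this, recall that every intersection of the $Y_i$ is connected. The edges are thus circles cut at one point. In dimension $\ge2$, each component of a face meets the boundary of that face, and this boundary is connected by induction.

The universal cover of $C_0$ is a convex polyhedron in $\HH^n$, bounded by lifts of the $Y_i$.

\begin{lemma}\label{lemma:wide}
Disjoint faces of this polyhedron are at distance at least $r$.
\end{lemma}
\begin{proof}
Let $F,F'$ be faces, and let $x\in F$ be within $r$ of $F'$. By Lemma~\ref{lemma:lattice}(1), at most $n$ lifts of the $Y_i$ pass within $r_{n+1}$ of $x$, and they are congruent to a subfamily of the $H_{\beta_i}$. So for some $j\le n$, no lift has distance from $x$ in $(r_j,r_{j+1}]$. The lifts within $r_j$ of $x$ have a common point $y$ within $r_{j+1}$ of $x$. The segment from $x$ to $y$ crosses no lift, so $y$ belongs to the polyhedron. Hence $y\in F\cap F'$.
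\end{proof}

Choose maps $u_i\colon M_0\to\RR/\ZZ$ with $u_i^{-1}(0)=Y_i$, equal near $Y_i$ to the signed distance. For $v\in V$, let $\bar v$ be the point of its orbit in $\mathcal C$. Define
\begin{equation}
\wh V\coloneqq\{(v,m)\in V\times M_0\mid u_i(m)\equiv\ip{\bar v}{\beta_i}\bmod\ZZ\ \text{ for all }i\},
\end{equation}
with $W$ acting on the first factor, and let $\varphi\colon\wh V\to V$ be the projection. The preimage of each flat tile is a copy of $C_0$. Thus $\wh V$ is connected and noncompact, and $\varphi$ is proper and surjective.

For $v\in w\mathcal C$, send $(v,m)$ to $wm\in M_0$. This is well defined, since $\ip{\bar v}{\beta_i}=0$ forces $m\in Y_i$. It is a local homeomorphism, since the $Y_i$ meet at the same angles as the hyperplanes $\beta_i^\perp$. We pull back the metric. As $\wh V$ is glued from copies of the compact piece $C_0$ in finitely many local patterns, it is complete. Therefore $\wh V$ is a standard manifold and an infinite cover of $M_0$. The tangent cones of its tiles at $(v,m)$ are arranged exactly as those of the flat tiles at $v$.

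For each independent $J\subset\Phi$, we have $\wh V^J=\varphi^{-1}(V^J)$ and
\begin{equation}\label{eq:degree}
\deg(\varphi\colon\wh V^J\to V^J)=1.
\end{equation}
Indeed, $\varphi^{-1}(0)$ is a single point by Lemma~\ref{lemma:lattice}(2). Near this point, $\varphi$ is a homeomorphism preserving the orientation and all coorientations.

\subsection{Immersed unions of tiles}
Let $f,\sigma,\iota,\eps$ be as in Corollary~\ref{cor:fold}. For $U\subset\{\sigma\ne0\}$, put
\begin{equation}
\wh U\coloneqq\{(x,y)\in U\times\wh V\mid f(x)=\varphi(y)\}.
\end{equation}
Note that $W_{(x,y)}=W_x$. If $U$ is open and invariant, the local homeomorphism $\wh U\to\wh V$ therefore makes $\wh U$ a standard manifold.

A \emph{tile of $T$} is the image of a flat tile under a continuous local inverse of $f$. After multiplying $f$ by a large constant, we may assume the following: for $|\sigma(x)|\ge\eps$, each flat tile containing $f(x)$ lifts to a tile containing $x$, on which $\sigma$ varies by less than $\eps/2$.

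Let $D$ be the union of the tiles that meet $\{\sigma\le-\eps\}$. It is a compact invariant neighborhood of this set in $\{\sigma<0\}$. It may overlap itself many times under $f$, and its boundary need not be convex. The next result shows that hyperbolization removes the overlaps.

\begin{prop}\label{prop:develop}
Let $\widetilde E$ be the universal cover of a component of $\wh D$. The developing map $\dev\colon\widetilde E\to\HH^n$ is injective, and its image is quasiconvex.
\end{prop}
\begin{proof}
The map $\dev$ is locally injective. Since $\pi_1(C_0)$ injects into $\Gamma_0$, the space $\widetilde E$ is tiled by copies of the universal cover of $C_0$, each mapped isometrically onto a convex polyhedron.

Suppose that two tiles $\tau,\tau'$ meet. The inverses of $\dev|_\tau$ and $\dev|_{\tau'}$ agree on a nonempty open and closed subset of the convex set $\dev\tau\cap\dev\tau'$, hence on all of it. So $\dev$ is injective on $\tau\cup\tau'$. Moreover $\tau\cap\tau'$, being a convex union of common faces, is a single face.

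Given $x,y\in\widetilde E$, take a shortest chain of tiles $\tau_0,\dots,\tau_m$ with $x\in\tau_0$, $y\in\tau_m$ and $F_i\coloneqq\tau_{i-1}\cap\tau_i\ne\varnothing$. Minimality gives $F_i\cap F_{i+1}=\varnothing$. Choose points $x_i\in F_i$ minimizing the length of the broken geodesic
\begin{equation}
x,\ x_1,\ \dots,\ x_m,\ y,
\end{equation}
each segment of which lies in the corresponding tile. All segments but the first and last have length $\ge r$, by Lemma~\ref{lemma:wide}. Varying $x_i$ inside $F_i$ shows that the two directions leaving $x_i$ satisfy~\eqref{eq:variation}, so all angles are $\ge\theta$.

If $m\ge2$, the choice of $r$ now gives $\dev x\ne\dev y$, and the geodesic between these points stays uniformly close to the image of $\dev$. If $m\le1$, injectivity was shown above, and the geodesic is close to the image because triangles are thin.
\end{proof}

\section{The main theorem}\label{sec:main}
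We first embed $\wh D$ in a closed standard manifold. We then perform the exchange, and finally make the result connected.

For the last step we need a hypersurface common to all our manifolds. There are finitely many decompositions $n=a+2\sum k_i$. Fix a lattice $\Gamma_0$ for each one, and let $\Gamma_*$ be their intersection, which is again a lattice. The stabilizer in $\Gamma_*$ of a spacelike $\Bbbk$-vector acts on its hyperplane with closed orientable quotient $S$. Choose two half-spaces on opposite sides of this hyperplane, whose translates under the stabilizer are all disjoint. Adjoin an element of $\Gamma_*$ that sends the complement of one into the other. By Klein combination, we get a convex cocompact group $G<\Gamma_*$ of infinite covolume, such that $S$ is non-separating in $\HH^n/G$. Let $Z\supset S$ be a compact convex neighborhood of the convex core.

\subsection{Closing up}
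\begin{prop}\label{prop:close}
There is a closed standard manifold $M'$ containing $\wh D$, equivariantly and compatibly with the maps to $M_0$. Moreover, over each component of $M'/W$ there is an equivariant isometric copy of $W\times Z$ disjoint from $\wh D$.
\end{prop}
\begin{proof}
We may treat the components of $\wh D/W$ separately, so assume that it is connected. Let $\overline\Gamma\coloneqq\Gamma_0\rtimes W$, a lattice with a projection $\rho\colon\overline\Gamma\to W$. We call the reflections in the hyperplanes $H_{\gamma\alpha}$, for $\gamma\in\Gamma_0$ and $\alpha\in\Phi$, \emph{standard reflections}. This family is invariant under conjugation in $\overline\Gamma$.

Take the component of $\wh D$ containing $\wh{D\cap P}\cong\wh D/W$. By Proposition~\ref{prop:develop}, its universal cover is a quasiconvex subset $E\subset\HH^n$. The lifts of the elements of $W$ that preserve this component form a subgroup $H<\overline\Gamma$, with $E/H=\wh D/W$. Thus $H$ is convex cocompact, and its point stabilizers on $E$ are generated by standard reflections. It has infinite covolume, since $H\cap\Gamma_0$ is conjugate into $\pi_1(\wh V)$.

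Choose a half-space disjoint from $E$ with pairwise disjoint $H$-translates. Do the same for the group $G$ and the preimage $E'\subset\HH^n$ of $Z$. After moving $(G,E')$ by an element of $\Gamma_0$, the complement of the second half-space lies in the interior of the first. By Klein combination, $H^*\coloneqq\langle H,G\rangle$ is convex cocompact, and $E/H\sqcup E'/G$ embeds in $\HH^n/H^*$ with the same local groups.

Now $H^*$ is separable. By Scott's compactness argument~\cite{scott}, it lies in a finite-index subgroup $\Gamma_1<\overline\Gamma$ such that $E/H\sqcup E'/G$ still embeds in $\HH^n/\Gamma_1$ with the same local groups.

It remains to remove unwanted torsion. Let $R$ be generated by the standard reflections in $\Gamma_1$, let $\Pi$ be a closed chamber of $R$, and let $\Gamma_\Pi$ be its stabilizer in $\Gamma_1$. Then $\Gamma_1=R\rtimes\Gamma_\Pi$. Consider the finite-index subgroup
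\begin{equation}
\Gamma'\coloneqq R\rtimes(\Gamma_\Pi\cap\Gamma_0),
\end{equation}
which does not depend on the choice of $\Pi$. The chamber is a strict fundamental domain for $R$, and $\Gamma_0$ acts freely. So the point stabilizers of $\Gamma'$ are those of $R$, and they are generated by standard reflections.

We claim that $H^*\subset\Gamma'$. No mirror of $R$ meets $E'$. Hence $G<\Gamma_0$ preserves a chamber, and $G\subset\Gamma'$.

Next, let $E_0\subset E$ be a component of the preimage of $\wh{D\cap P}$, and let $H_0<H$ be its stabilizer. Then $H_0\subset\Gamma_0$, since no nontrivial element of $W$ sends an interior point of $P$ into $P$. A reflection of $R$ whose mirror meets $E$ belongs to $H$. So no mirror cuts a tile, and two tiles of $E_0$ with a common point lie on the same side of every mirror through it. It follows that $E_0$ lies in one chamber, and $H_0\subset\Gamma'$.

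Finally, $H$ is generated by the elements $h$ with $hE_0\cap E_0\ne\varnothing$. Since $E_0/H_0=E/H$, each of them is the product of an element of a point stabilizer and an element of $H_0$. The point stabilizers lie in $R$, so the claim is proved.

Now let $M'$ be the quotient of $W\times\HH^n$ by the free action $\gamma(w,x)=(w\rho(\gamma)^{-1},\gamma x)$ of $\Gamma'$. The group $W$ acts on the left, and $(w,x)\mapsto w[x]$ is an equivariant local isometry to $M_0$. This manifold has all the required properties.
\end{proof}

\subsection{The exchange}
\begin{prop}\label{prop:exchange}
There are closed standard manifolds $M',M''$ and maps $g'\colon M'/K\to A$, $g''\colon M''/K\to A$ such that $[g'']-[g']$ has the same Pontryagin numbers as the projection $T/K\to A$. Every component of $M'/K$ and $M''/K$ contains, in its nonsingular part, a copy of $Z$ that is sent to a base point $*\in A$.
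\end{prop}
\begin{proof}
Take $M'$ from Proposition~\ref{prop:close}, and let $g'$ be constant. Put
\begin{equation}
U_+\coloneqq\{\sigma>\eps\},\qquad U_-\coloneqq\{\sigma\le-2\eps\},\qquad M''\coloneqq(M'\setminus\wh U_-)\cup\wh U_+.
\end{equation}
Here the part of $\wh U_+$ over $\{\eps<\sigma<2\eps\}$ is glued to the part of $M'$ over $\{-2\eps<\sigma<-\eps\}$ by $(x,y)\mapsto(\iota x,y)$. This gluing is equivariant and commutes with the maps to $M_0$. It sends the end of each open manifold to the inner side of the collar of the other. Hence $M''$ is a closed standard manifold.

Choose a map $c\colon A\to A$, homotopic to the identity, with $c(B)=*$. Define $g''$ on $\wh U_+$ as the projection to $A$ followed by $c$, and elsewhere as the constant $*$. It is continuous by Corollary~\ref{cor:fold}(3), and it is $W$-invariant. We use the same names for invariant maps and for the maps they induce on quotients.

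Write $\mathrm{pr}\colon T\to A$ for the projection. By Lemma~\ref{lemma:standard} and Proposition~\ref{prop:mirrors}, it is enough to prove that
\begin{equation}\label{eq:strata}
g''_*[(M'')^J]-g'_*[(M')^J]=\mathrm{pr}_*[T^J]
\end{equation}
for every independent $J\subset\Phi$. Over $\{\sigma>2\eps\}$, the projection from $(M'')^J$ to $T^J$ is proper and has degree one, by~\eqref{eq:degree}.

If $|J|<n$, we can compute in $H_{n-|J|}(A,*)$. Everything outside $\{\sigma>2\eps\}$ is sent to $*$ by $g''$ and by $c\circ\mathrm{pr}$, and $g'$ contributes zero. This gives~\eqref{eq:strata}. If $|J|=n$, the equation compares signed counts of points. By Corollary~\ref{cor:fold}(3), the exchange removes no point of $(M')^J$. It adds one point for each point of $T^J$, with the same sign. So~\eqref{eq:strata} holds in this case too.

We turn to the last assertion. By Corollary~\ref{cor:fold}(4) and the connectedness of $C_0$, the part of $M''/W$ over $\{\sigma\ge2\eps\}$ lies in a single component $O$. If a component of $M'/W$ meets $\wh U_-/W$, then all that remains of it lies in $O$, including its copy of $Z$. There is at least one such component. The components of $M''/W$ other than $O$ are untouched components of $M'/W$. So there is a copy of $W\times Z$ over every component of $M'/W$ and of $M''/W$, and the assertion follows.
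\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Write $x$ as a nonempty sum of classes~\eqref{eq:generators}. We may assume that all the maps $A\to X$ send $*$ to the same point. Apply Proposition~\ref{prop:exchange} and Example~\ref{ex:torus} to each summand, reversing orientations where a sign occurs. We obtain closed connected oriented hyperbolic orbifolds $Q_1,\dots,Q_m$, whose underlying spaces are PL manifolds, and maps $Q_i\to X$ whose Pontryagin numbers add up to those of $x$.

Each $Q_i$ contains a non-separating totally geodesic copy of $S$, away from the singular set, near which its map is constant. Cut along these copies. The two resulting boundary components $S_i^+,S_i^-$ inherit the two orientations of $S$. Glue $S_i^+$ to $S_{i+1}^-$, with indices modulo $m$.

The result $Q$ is a closed connected oriented hyperbolic orbifold with the same local groups, hence a hyperbolic quotient. It inherits a map to $X$. Attaching $S\times(2m\text{-gon})$ to $\bigsqcup Q_i\times[0,1]$ along alternate sides gives a bordism over $X$ from $\bigsqcup Q_i$ to $Q$. So $Q\to X$ has the required Pontryagin numbers.
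\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the theorem of Milnor and Novikov (see~\cite{stong}), $\Omega_*^{SO}$ modulo torsion is a polynomial ring with one generator in each dimension $4j$. A class is a generator exactly when its Pontryagin number $s_j$ is $\pm p$, if $2j+1$ is a power of a prime $p$, and $\pm1$ otherwise. Now $s_j(\CP^{2j})=2j+1$ is odd, and it is prime for $j\le3$. So in dimension $4k$ the products of complex projective spaces span a subgroup of finite odd index $d$, with $d=1$ for $k\le3$. Apply Theorem~\ref{thm:exact} with $X$ a point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:higher}]
The products of the spaces $\CP^{2j}$, including the point, form a basis of $\Omega_*^{SO}\otimes\QQ$. They define a map from a wedge of sphere spectra to $\mathrm{MSO}$, whose cofiber $\mathcal F$ has finite homotopy groups. Put $d\coloneqq\prod_{i=0}^n|\pi_i\mathcal F|$. By the Atiyah--Hirzebruch spectral sequence, $d$ annihilates $\mathcal F_n(N)$. Therefore $d\,[\mathrm{id}_N]\in\Omega_n^{SO}(N)$ comes from the wedge of spheres. By the Pontryagin--Thom construction, this means that it is a sum of classes~\eqref{eq:generators}. Apply Theorem~\ref{thm:exact} with $X=N$. The monomial $p_I=1$ shows that the resulting map has degree $d$.
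\end{proof}

\end{document}
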